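\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{enumitem}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bO}{\mathbb{O}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ty}{\mathrm{Ty}}
\newcommand{\Tm}{\operatorname{Tm}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\Un}{\mathsf{U}}
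\newcommand{\Nat}{\mathsf{N}}
\newcommand{\St}{\mathsf{S}}
\newcommand{\refl}{\mathsf{refl}}
\newcommand{\pair}{\mathsf{pair}}
\newcommand{\app}{\mathsf{app}}
\newcommand{\fst}{\mathsf{fst}}
\newcommand{\snd}{\mathsf{snd}}
\newcommand{\ap}{\mathsf{ap}}
\newcommand{\glue}{\mathsf{glue}}
\newcommand{\inn}{\mathsf{in}}
\newcommand{\iscontr}{\mathsf{isContr}}
\newcommand{\Equiv}{\mathsf{Equiv}}
\newcommand{\ty}{\;\mathsf{type}}
\newcommand{\po}{\phi_{\bO}}
\newcommand{\pt}{\phi_{\bT}}
\newcommand{\ps}{\phi_{\bS}}
\newcommand{\yo}{\mathbf{y}}
\newcommand{\syn}{\mathrm{s}}
\newcommand{\sem}{\mathrm{v}}
\setlist[itemize]{leftmargin=1.5em}
\setlist[enumerate]{leftmargin=*,label=(\roman*)}

\begin{document}

\title[Conservativity of judgmental equality]{Conservativity of judgmental equality in univalent type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the judgmental equalities of homotopy type theory contribute nothing to what it can prove or define.
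One may delete every computation rule, leaving only a path in its place.
In the other direction, one may give every set an equivalent copy that satisfies equality reflection.
The three resulting theories, which have natural numbers, W-types, pushouts and a hierarchy of univalent universes, have the same types up to equivalence and the same terms up to homotopy, and this remains true under any additional axioms.
This is the univalent counterpart of Hofmann's conservativity theorem, whose proof depends on uniqueness of identity proofs.
We also show that all three theories satisfy homotopy canonicity.
The method is to glue the syntax to a strict model in simplicial presheaves on the syntax itself.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Intensional type theory has two kinds of equality.
The \emph{identity type} is a type like any other, and in the homotopical semantics it denotes a space of paths \citep{aw,kl-sset}.
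\emph{Judgmental equality}, which includes the computation rules, is imposed from outside, and denotes literal equality of morphisms in a model category.
Only the first has an invariant meaning in homotopy theory.
One may therefore suspect that the second is just a convenience, and that the theorems of homotopy type theory do not depend on how much of it we allow.
But judgmental equalities are used silently in nearly every proof, and unlike paths they are automatically coherent in all dimensions, so the suspicion is hard to confirm.

The tension between the two equalities runs through the work of \citet{shulman-inv} on inverse diagrams.
In the semantics it produces the coherence problem, which he solved for a class of $(\infty,1)$-toposes, while noting that one could try to weaken the type theory instead.
In the syntax it is the reason why canonicity must be stated up to homotopy, in which form he proved it for a 1-truncated theory.
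Both results have since been carried much further.
Every Grothendieck $(\infty,1)$-topos has strict univalent universes \citep{shulman-all}; two recent preprints identify homotopy type theory with the internal language of elementary $(\infty,1)$-toposes \citep{maruyama,il}; and homotopy canonicity without truncation was announced by \citet{ks} and proved constructively by \citet{bocquet-rezk}.
These results concern the traditional supply of judgmental equalities.
They leave us to ask whether that choice matters:
\begin{enumerate}[label=(\alph*)]
\item If the computation rules are weakened to paths, can the same theorems be proved?\label{q:weak}
\item How much judgmental equality can be added without proving new theorems?\label{q:strong}
\item Does a theory with no computation rules still have computational content?\label{q:canon}
\end{enumerate}

Under uniqueness of identity proofs, \ref{q:weak} and \ref{q:strong} are well understood.
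\citet{hofmann-cons} showed that equality reflection is conservative over that principle together with function extensionality; see also \citet{wst} and \citet{kli}, and \citet{bw} for the removal of computation rules.
The idea is to replace each conversion by a transport, and to use uniqueness of identity proofs to see that the choices involved do not matter.
Univalence rules out this argument.
Theories with propositional computation rules were studied by \citet{vdb} and \citet{bdb}.
\citet{bocquet-coh,bocquet-towards} posed the conservativity problem in the homotopical setting, in both directions, and reduced it to acyclicity conditions, while \citet{spadetto} solved it for a fragment in which the types are sets.
More recently, \citet{cs} proved a conservativity theorem between weakened cubical theories, leaving the comparison of weak with strict rules as a goal.
I know of no published answer to \ref{q:weak} or \ref{q:strong} for Martin-L\"of type theory with univalent universes.

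In this paper we answer all three questions.
We compare three theories
\[ \bO \longrightarrow \bH \longrightarrow \bE. \]
The middle one is ordinary homotopy type theory, with natural numbers, W-types, pushouts, and infinitely many univalent universes.
In $\bO$ there are no computation rules at all, not even for functions.
In $\bE$ there is, for each set, an equivalent type in which any two elements joined by a path are judgmentally equal.
Our main result (Theorem~\ref{thm:main}) is that \emph{if a type can be written in $\bO$, then each of its terms in $\bH$ or $\bE$ is homotopic to a term of $\bO$}.
Since types are terms of universes, the three theories also define the same types.
The result persists under arbitrary axioms, such as excluded middle, choice or resizing.

Thus the weakened type theory is equivalent to the usual one.
At the same time, set-level mathematics inside univalent foundations may be carried out as in extensional type theory, with judgmental proof irrelevance and judgmental algebraic laws, without affecting the theorems, even those about higher types.
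The restriction to sets is optimal, since any type with equality reflection is a set.
As for \ref{q:canon}, we show that in each of the three theories every closed natural number is homotopic to a numeral (Theorem~\ref{thm:canon}).

The proof takes place in simplicial presheaves on the syntax, where the terms of a type $A$ form a discrete presheaf.
We turn this presheaf into a homotopy type $|A|$ by nullifying the syntactic based path spaces.
The key observation is that the universe of all the types $|A|$ is itself null, and this gives short proofs that $A\mapsto|A|$ preserves the type formers up to equivalence.
We then make that universe into a strict model of $\bE$ and glue it to the syntax twice.
Gluing to the weak theory extracts a term of $\bO$ from a strict proof.
Gluing to the strict theory shows that this term is homotopic to the original one.

Several ingredients come from earlier work.
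Strictification by way of presheaves is the strategy of \citet{nu} and \citet{cherradi}, and a related strictification appears in \citet{il}.
The construction $A\mapsto|A|$ is a relative of Bocquet's strict Rezk completion, and its properties are internal forms of known facts about localizations of syntactic categories \citep{kapulkin,cisinski}.
Our gluing is a binary logical relation in the sense of \citet{shulman-inv} and \citet{khs}, restricted to relations that represent equivalences, as in \citet{tts} and \citet{kl-htt}.
The use of subterminal objects to separate syntax from semantics follows \citet{sh}, and the construction in Lemma~\ref{lem:rect} is a W-type with reductions in the sense of \citet{swan}.
The metatheory is ZFC with Grothendieck's axiom of universes.

\subsection*{Organization}

In \S\ref{sec:theories} we define the three theories, and in \S\ref{sec:presheaves} the presheaf category in which we compare them.
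The types $|A|$ are constructed in \S\ref{sec:realization}.
In \S\ref{sec:corr} we set up the gluing and treat the basic type formers, postponing universes and inductive types to \S\ref{sec:inductive}.
Up to that point we work only up to homotopy.
Strictness enters in \S\ref{sec:model}, where we build the model of $\bE$, and in \S\ref{sec:strict}, where the same device is applied to the gluing.
The main theorems are deduced in \S\ref{sec:main}.

\section{Three type theories}\label{sec:theories}

Our models are categories with families whose types are sorted by levels $i\in\mathbb{N}$.
Thus a model has a category of contexts with a terminal object, presheaves $\Tm_i\to\Ty_i$, and context extensions $\Gamma.A$.
It also has types $\Un_i$ of level $i+1$, with natural bijections $\Tm(\Un_i)\cong\Ty_i$ which we leave implicit.
As in Agda, the levels are not cumulative.
A type theory is given by operations, which must commute with substitution, and equations.
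Being generalized algebraic, it has an initial model, and we take this as its syntax.
We write $\equiv$ for judgmental equality.

A \textbf{schema} is a finite list of entries of the form $\vec x:\vec A\vdash B\ty$ or $\vec x:\vec A\vdash b:B$.
The first kind of entry declares a metavariable $B$ of some specified level, the second declares a metavariable $b$, and later entries may mention earlier ones.
Each of our type formers is described by four successive schemas $\Theta_0,\Theta_1,\Theta_2,\Theta_3$.
Its \textbf{formation operations} produce an instance of $\Theta_1$ from any instance of $\Theta_0$.
Over these, its \textbf{elimination operations} produce an instance of $\Theta_3$ from any instance of $\Theta_2$.
\begin{itemize}
\item For identity types, $\Theta_0$ is $(A\ty;\ a:A)$, and
\begin{align*}
\Theta_1&=\big(y:A\vdash Z(y)\ty;\ \ r:Z(a)\big),\\
\Theta_2&=\big(y:A,\,z:Z(y)\vdash C(y,z)\ty;\ \ d:C(a,r)\big),\\
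\Theta_3&=\big(y,z\vdash s(y,z):C(y,z);\ \ h:\Id(s(a,r),d)\big).
\end{align*}
The formation operations are written $\Id(a,y)$ and $\refl$.
\item For dependent products, $\Theta_0$ is $(A\ty;\ x:A\vdash B(x)\ty)$, and
\begin{align*}
\Theta_1&=\big(Z\ty;\ \ z:Z,\,x:A\vdash\app(z,x):B(x)\big),\\
\Theta_2&=\big(x:A\vdash t(x):B(x)\big),\\
\Theta_3&=\big(f:Z;\ \ x:A\vdash h(x):\Id(\app(f,x),t(x))\big).
\end{align*}
We write $\Pi_AB$ for the type and $\lambda x.t(x)$ for $f$, and abbreviate $\app(z,x)$ to $zx$.
\item For dependent sums, $\Theta_0$ is the same, and
\begin{align*}
\Theta_1&=\big(Z\ty;\ \ x:A,\,y:B(x)\vdash\pair(x,y):Z\big),\\
\Theta_2&=\big(z:Z\vdash C(z)\ty;\ \ x,y\vdash d(x,y):C(\pair(x,y))\big),\\
\Theta_3&=\big(z\vdash s(z):C(z);\ \ x,y\vdash h(x,y):\Id(s(\pair(x,y)),d(x,y))\big).
\end{align*}
We write $\Sigma_AB$ for the type.
The unit type, which we include at each level, is the nullary version.
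\end{itemize}
We call these the \textbf{basic formers}.
The \textbf{inductive formers} are the empty type, the type $\Nat$ of natural numbers, W-types, and pushouts.
They follow the pattern of dependent sums: $\Theta_1$ declares a type $Z$ and its constructors, $\Theta_2$ declares a motive $C$ and a method $d$ for each constructor, and $\Theta_3$ declares a section $s$ and a \emph{computation path} $h$ for each constructor.
The constructor of a W-type is $x:A,\,f:B(x)\to Z\vdash\mathsf{sup}(x,f):Z$, and its computation path has type
\[\Id\big(s(\mathsf{sup}(x,f)),\ d(x,f,\lambda y.s(fy))\big).\]
The pushout of $x:K\vdash f(x):A$ and $x:K\vdash g(x):B$ has point constructors $\mathsf{inl}$ and $\mathsf{inr}$, and a path constructor $\glue(x):\Id(\mathsf{inl}(f(x)),\mathsf{inr}(g(x)))$ whose computation path has type
\[\Id\big(\mathsf{apd}_s(\glue(x))\cdot h_{\mathsf{inr}}(g(x)),\ \ \ap_{\glue(x)_*}(h_{\mathsf{inl}}(f(x)))\cdot d_{\glue}(x)\big).\]
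The level of $Z$ is the maximum of the levels of the parameters (zero for the empty type and $\Nat$), and motives may have any level.

As usual, we put $\iscontr(A)\equiv\Sigma_{x:A}\Pi_{y:A}\Id(x,y)$, and $\Equiv(A,B)$ is the type of functions with contractible fibers.

\begin{defn}
The theory $\bO$ has the operations above, together with operations inhabiting
\[\iscontr\big(\Sigma_{g:\Pi_AB}\,\Pi_{x:A}\,\Id(fx,gx)\big)
\qquad\text{and}\qquad
\iscontr\big(\Sigma_{B:\Un_i}\Equiv(A,B)\big)\]
for $f:\Pi_AB$ and $A:\Un_i$ respectively.
These are function extensionality and univalence.
It has no equations beyond the laws of substitution.
\end{defn}

The letter stands for ``objective'', the term of \citet{bdb}.
The next lemma contains all the reasoning that we need to do inside $\bO$.

\begin{lem}\label{lem:weak}
The following can be derived in $\bO$.
\begin{enumerate}
\item Given $y:A,\,p:\Id(a,y)\vdash B(y,p)\ty$, there are terms $p_*u:B(y,p)$ and $p^*v:B(a,\refl)$, depending on $u:B(a,\refl)$ and $v:B(y,p)$, and paths in $\Id(\refl_*u,u)$, $\Id(p^*p_*u,u)$ and $\Id(p_*p^*v,v)$.\label{weak:transport}
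\item For $z:\Sigma_AB$ there are terms $\fst z:A$ and $\snd z:B(\fst z)$, and a path in $\Id(\pair(\fst z,\snd z),z)$.
When $z$ is $\pair(x,y)$, there are paths $p:\Id(x,\fst z)$ and $q:\Id(p_*y,\snd z)$.\label{weak:sigma}
\end{enumerate}
\end{lem}
\begin{proof}
The eliminator for $\Id$ gives $p_*$ and the first path in~\ref{weak:transport}.
It also gives inverses, concatenation, and the action on paths of any term with a free variable.
For $p^*$, eliminate into $B(y,p)\to B(a,\refl)$, starting from $\lambda u.u$.
For the other two paths, eliminate $p$, having first quantified over $v$ in the last case.
When $p$ is $\refl$, both are obtained by concatenating computation paths.

For~\ref{weak:sigma}, define $\fst$ by the eliminator with method $x$, and let $p$ be the inverse of its computation path.
Define $\snd$ with method $p_*y$, and let $q$ be the inverse of its computation path.
By eliminating $q$ and $p$, we connect $\pair(\fst z,\snd z)$ to $\pair(\fst z,p_*y)$, then to $\pair(x,\refl_*y)$, and so to $\pair(x,y)$.
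The eliminator for $\Sigma_AB$ extends this path to all $z$.
\end{proof}

\begin{defn}
The theory $\bH$ is obtained from $\bO$ by adding equations.
For each computation path $h$, except that of $\glue$, the two endpoints of $h$ are judgmentally equal and $h\equiv\refl$.
In addition, the judgmental $\eta$-rules hold for dependent products, dependent sums and unit types.
\end{defn}

In particular, pushouts in $\bH$ follow the convention of \citet{hottbook}: they compute judgmentally on points and propositionally on paths.

\begin{defn}
The theory $\bE$ is obtained from $\bH$ by adding, for each type $A$ and each proof $w$ that $A$ is a set,
\begin{itemize}
\item a type $\St(A,w)$ of the same level, usually written $\St A$;
\item a term $x:A\vdash\inn(x):\St A$, and a proof that $\lambda x.\inn(x)$ is an equivalence; and
\item the \textbf{equality reflection} rule\quad $x:\St A,\ y:\St A,\ p:\Id(x,y)\ \vdash\ x\equiv y$.
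\end{itemize}
\end{defn}

If $A$ is a proposition, then any two terms of $\St A$ are judgmentally equal, as for the strict propositions of \citet{gcst}.
If $A$ is a ring, then $\St A$ is an isomorphic ring whose laws hold judgmentally.
By the $\eta$-rule, types of functions into $\St A$ inherit equality reflection, and an equivalence between two types with equality reflection is a judgmental isomorphism.

\begin{rmk}\label{rmk:optimal}
Any type with equality reflection is a set, because $\Id(p,\refl)$ is then a well-formed motive for eliminating $p:\Id(x,y)$.
Nor could we impose the rule on all sets themselves, rather than on copies of them.
Applied to the contractible type $\Sigma_{y:A}\Id(x,y)$, it would give equality reflection for every $A$, which contradicts univalence.
\end{rmk}

From now on, $\bT$ denotes one of $\bH$ and $\bE$.
Every model of $\bT$ is a model of $\bO$, so there is a unique morphism $\iota$ from the syntax of $\bO$ to that of $\bT$.

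\section{Presheaves on the syntax}\label{sec:presheaves}

Let $\sG$ be the category whose objects are the contexts of $\bT$, the contexts of $\bO$, and one further object $\star$.
The two categories of contexts are full subcategories.
A morphism from a context $\Delta$ of $\bT$ to a context $\Gamma$ of $\bO$ is a substitution $\Delta\to\iota\Gamma$.
The object $\star$ is terminal, and there are no other morphisms.

We define presheaves $\Tm_i\to\Ty_i$ on $\sG$.
At a context of either theory they consist of the terms and types of that theory, restriction from $\bO$ to $\bT$ is given by $\iota$, and at $\star$ they are empty.
Since $\iota$ preserves context extension, the pullback of $\Tm_i$ along $A:\yo c\to\Ty_i$ is the representable presheaf $\yo(c.A)$.
The empty contexts of the two theories represent subterminal presheaves
\[\pt\subseteq\po\subseteq 1.\]

Let $\sP$ be the category of simplicial presheaves on $\sG$ with the injective model structure.
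Its cofibrations are the monomorphisms, its weak equivalences are objectwise, and its fibrations are in particular objectwise Kan fibrations.
We use the following result.

\begin{thm}[\citealp{shulman-all}]\label{thm:shulman}
The fibrations of $\sP$ interpret Martin-L\"of type theory with unit types, dependent sums and dependent products satisfying judgmental $\beta$- and $\eta$-rules, identity types with their judgmental computation rule, and function extensionality.
For each sufficiently large inaccessible cardinal $\kappa$, the fibrations with fibers of cardinality less than $\kappa$ are closed under these operations, and they are the pullbacks of a single univalent fibration with fibrant base.
\end{thm}

Fix such cardinals $\kappa_0<\kappa_1<\cdots$, giving universes $\cU_0:\cU_1:\cdots$.
We call the internal type theory of $\sP$ the \textbf{ambient} theory; any object of $\sP$ can serve as a context for it.
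We write its identity types as $x=y$, reserving $\Id$ for the syntax, and we say \emph{strictly equal}, or write $\equiv$, for equality of morphisms in $\sP$.
To define an ambient operation it is enough to perform a construction once, in the context of its generic arguments.
Stability under substitution is then automatic.

By the \textbf{stalks} of a fibration $X\to\Delta$ we mean the fibers of the Kan fibrations $X(c)\to\Delta(c)$ over vertices.
The stalks of an identity type are equivalent to path spaces of stalks.
A type is contractible if and only if all its stalks are, and so a proposition holds if and only if all its stalks are nonempty.
We call a morphism of $\sP$ a \textbf{covering} if it is objectwise a covering map of simplicial sets.

\begin{lem}\label{lem:cover}
\leavevmode
\begin{enumerate}
\item Every covering is a fibration, and as an ambient type it satisfies equality reflection.
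\item Every ambient type $X$ has a propositional truncation $\|X\|$ which is a subobject of its context.
\item Every ambient set $X$ has an equivalence $X\to\St X$ to a covering of the same level.
\end{enumerate}
\end{lem}
\begin{proof}
Covering maps have unique lifts against acyclic cofibrations of simplicial sets.
Hence objectwise lifts are natural, and fiberwise homotopies are constant.
This gives (i).

For (ii), take the image of $X$ in its context.
Objectwise this is a union of components, so it is a covering.
If $X$ maps to a proposition $P$, then over the image all stalks of $P$ are nonempty, so $P$ holds there.

For (iii), take objectwise the covering associated to the local system formed by the sets of components of the stalks.
It is a quotient of $X$, functorially in the object of $\sG$.
The quotient map is an equivalence because the stalks of a set are homotopy discrete.
\end{proof}

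Regard presheaves of sets as discrete simplicial presheaves.
Every map between them is a covering, so $\po$, $\pt$, $\Ty_i$ and the families $\Tm A$ are ambient types of level zero.
A section of $\Tm A\to\Ty_j$ over $\yo c$ is the same as a type in context $c.A$, and similarly for terms \citep{hofmann-hoas}.
Thus in the context $\po$, each operation of $\bO$ is an ambient function, with binders represented by ambient functions.
For instance, dependent products give
\[\Pi:\prod_{A:\Ty_i}(\Tm A\to\Ty_j)\to\Ty_{\max(i,j)}.\]
In the context $\pt$ the same holds for $\bT$, and its equations hold strictly.
Note that $\Tm A$ is an ambient set, whose equality is the judgmental equality of the syntax.
An element of $\Tm\Id(a,b)$ does not yield $a=b$.

We need two special properties of the ambient theory.

\begin{lem}[Choice]\label{lem:choice}
For $A:\Ty_i$ and a family $Y$ over $\Tm A$, we have $\big(\prod_a\|Y(a)\|\big)\to\big\|\prod_aY(a)\big\|$.
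\end{lem}
\begin{proof}
Let $\Delta$ be the context containing $A$, $Y$ and the hypothesis.
Over a vertex $\yo c\to\Delta$, the type $\Tm A$ becomes $\yo(c.A)$.
So the vertices of the corresponding stalk of $\prod_aY(a)$ are those of a stalk of $Y$ at $c.A$, which is nonempty.
\end{proof}

\begin{lem}\label{lem:whitehead}
Let $(X_t)_{t:T}$ be a family of merely inhabited ambient types, such that each identity type of each $X_t$ is merely equivalent to some $X_{t'}$.
Then every $X_t$ is contractible.
\end{lem}
\begin{proof}
The stalks of the family form a class of nonempty Kan complexes which is closed, up to equivalence, under taking the space of paths between two vertices.
So they are connected, and by induction all their homotopy groups vanish.
\end{proof}

\section{The homotopy type of a syntactic type}\label{sec:realization}

In this section we work in the ambient context $\po$.
For $A:\Ty_i$ and $a:\Tm A$, let
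\[\Sing(A,a)\equiv\sum_{b:\Tm A}\Tm\Id(a,b).\]
This type has the element $(a,\refl)$, and our aim is to force it to be contractible.

\begin{defn}
An ambient type $Z$ is \textbf{null} if the inclusion of constant functions $Z\to(\Sing(A,a)\to Z)$ is an equivalence for all $(A,a)$ in the discrete presheaf $\coprod_i\Tm_i$.
A map $e:Y\to X$ is a \textbf{null equivalence} if precomposition $(X\to Z)\to(Y\to Z)$ is an equivalence for all null $Z$, of every level.
It is a \textbf{nullification} if moreover $X$ is null.
\end{defn}

The following facts hold for nullification at any family of inhabited types; see \citet{rss}.

\begin{lem}\label{lem:null}
Propositions are null, and null types are closed under equivalence, identity types, dependent sums, and products indexed by any type.
Let $e:Y\to X$ be a nullification and $Z$ a family of null types over $X$.
\begin{enumerate}
\item Precomposition $\prod_xZ(x)\to\prod_yZ(ey)$ is an equivalence.
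In particular, $e$ is surjective.\label{null:dep}
\item If $V(y)\to Z(ey)$ is a nullification for each $y$, then so is $\sum_yV(y)\to\sum_xZ(x)$.\label{null:sum}
\end{enumerate}
\end{lem}
\begin{proof}
The closure properties follow directly from function extensionality.
For~\ref{null:dep}, precomposition with $e$ is an equivalence on functions into $X$ and on functions into $\sum_xZ(x)$; take the fiber over the identity of $X$.
Surjectivity is the case $Z(x)\equiv\|\sum_y ey=x\|$.
For~\ref{null:sum}, if $W$ is null then
\[\prod_x(Z(x)\to W)\;\simeq\;\prod_y(Z(ey)\to W)\;\simeq\;\prod_y(V(y)\to W).\qedhere\]
\end{proof}

\begin{lem}\label{lem:exists}
There is a family of nullifications $\eta:\Tm A\to|A|$, indexed by $A:\Ty_i$, with $|A|:\cU_0$.
\end{lem}
\begin{proof}
In the $(\infty,1)$-category presented by $\sP$, consider the factorization system \citep[5.5.5.7]{lurie} generated by the projections $\yo(c.A.\Id(a,-))\to\yo c$.
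These are the pullbacks of the family $\Sing$ to representables.
By inspecting stalks, we see that a fibration is in the right class exactly when it is null as an ambient type.
Any pullback of a generator is a colimit of generators, and colimits are universal, so the left class is stable under pullback.

Now factor $\Tm_i\to\Ty_i$, and represent the right factor by a fibration.
The left factor remains orthogonal to null types after any substitution, which is the required property.
The factorization is constructed by the small object argument from countable data, so it can be taken to have level zero.
\end{proof}

\begin{lem}\label{lem:paths}
If $Z$ is null and $f:\Tm A\to Z$, then $\Tm\Id(a,b)\to(fa=fb)$.
Consequently, if $\iscontr(A)$ has a term, then $|A|$ is contractible.
\end{lem}
\begin{proof}
The function $(b,p)\mapsto fb$ on $\Sing(A,a)$ is constant; compare its values at $(a,\refl)$ and $(b,p)$.
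A term of $\iscontr(A)$ yields $a:\Tm A$ and an element of $\prod_b\Tm\Id(a,b)$.
Hence $\prod_b\eta a=\eta b$, and Lemma~\ref{lem:null}\ref{null:dep} applies.
\end{proof}

Nullification does not preserve identity types in general, because the universe of null types need not be null.
However, we only need a small part of that universe.
Let
\[\cM_i\equiv\Big\{X:\cU_i\ \Big|\ \big\|\textstyle\sum_{A:\Ty_i}|A|\simeq X\big\|\Big\}.\]
The types in $\cM_i$ are null.

\begin{thm}\label{thm:null}
The type $\cM_i$ is null.
\end{thm}
\begin{proof}
Let $P\equiv\Sing(A,a)$.
By ambient univalence, the identity types of $\cM_i$ are types of equivalences between null types, so they are null.
This says that the constant map $\cM_i\to(P\to\cM_i)$ is an embedding.

To see that it is surjective, let $F:P\to\cM_i$.
By two applications of Lemma~\ref{lem:choice}, we may assume that $F(b,p)=|B(b,p)|$ for some $B:P\to\Ty_i$.
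Lemma~\ref{lem:weak}\ref{weak:transport} gives functions $p_*$ and $p^*$ between $\Tm B(a,\refl)$ and $\Tm B(b,p)$.
By Lemma~\ref{lem:paths}, they induce inverse equivalences $|B(a,\refl)|\simeq|B(b,p)|$.
So $F$ is equal to a constant function.
\end{proof}

It follows that for $B:\Tm A\to\Ty_j$, the function $a\mapsto|B(a)|$ has a unique extension $\widehat B:|A|\to\cM_j$.
By Lemma~\ref{lem:null}\ref{null:sum}, the canonical map
\begin{equation}\label{eq:sum}
\sum_{a:\Tm A}\Tm B(a)\longrightarrow\sum_{x:|A|}\widehat B(x)
\end{equation}
is a nullification.

\begin{prop}\label{prop:id}
If $B(b)\equiv\Id(a,b)$, then $\sum_x\widehat B(x)$ is contractible.
Hence $|\Id(a,b)|\simeq(\eta a=\eta b)$.
\end{prop}
\begin{proof}
Here the domain of~\eqref{eq:sum} is $\Sing(A,a)$, whose map to the unit type is a nullification by definition.
Since $\widehat B(\eta a)$ is inhabited, it follows that $\widehat B(x)\simeq(\eta a=x)$ for all $x$.
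\end{proof}

\begin{prop}\label{prop:sigma}
The map $\pair$ induces an equivalence $\sum_x\widehat B(x)\simeq|\Sigma_AB|$.
\end{prop}
\begin{proof}
It suffices to show that $\pair:\sum_a\Tm B(a)\to\Tm\Sigma_AB$ is a null equivalence.
Let $u\equiv(\fst,\snd)$, and let $Z$ be null.
For $g:\Tm\Sigma_AB\to Z$ we have $g\circ\pair\circ u=g$, by Lemmas~\ref{lem:weak}\ref{weak:sigma} and~\ref{lem:paths}.

Now let $f:\sum_a\Tm B(a)\to Z$ and $(a',b')\equiv u(\pair(a,b))$.
With $p$ and $q$ as in Lemma~\ref{lem:weak}\ref{weak:sigma}, we have
\[f(a',b')=f(a',p_*b)=f(a,\refl_*b)=f(a,b).\]
The outer steps are instances of Lemma~\ref{lem:paths}.
The middle one holds because the function $(y,r)\mapsto f(y,r_*b)$ on $\Sing(A,a)$ is constant.
Thus $f\circ u\circ\pair=f$.
\end{proof}

\begin{prop}\label{prop:pi}
The map $\app$ induces an equivalence
\[e_B:|\Pi_AB|\longrightarrow\prod_{a:\Tm A}|B(a)|\;\simeq\prod_{x:|A|}\widehat B(x).\]
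\end{prop}
\begin{proof}
We apply Lemma~\ref{lem:whitehead} to the family of all fibers of all the maps $e_B$, for $B:\Tm A\to\Ty_j$.
Given $y:\prod_a|B(a)|$, Lemma~\ref{lem:choice} merely provides $t:\prod_a\Tm B(a)$ with $\eta\circ t=y$.
Then $e_B(\eta(\lambda a.t(a)))=y$, by the computation path and Lemma~\ref{lem:paths}.
So the fibers are merely inhabited.

An identity type of a fiber of $e_B$ is equivalent to a fiber of the action of $e_B$ on paths.
As $\eta$ is surjective, we need only consider paths from $\eta f$ to $\eta g$, for $f,g:\Tm\Pi_AB$.
Fix $f$, and put
\[B_g(a)\equiv\Id(fa,ga),\qquad H(g)\equiv\Pi_AB_g.\]
By function extensionality in $\bO$, Lemma~\ref{lem:paths} and Proposition~\ref{prop:sigma}, the type $\sum_v\widehat H(v)$ is contractible.
Since $H(f)$ has a term, we get $\widehat H(v)\simeq(\eta f=v)$ for all $v:|\Pi_AB|$.
Using Proposition~\ref{prop:id}, we can therefore form the composites
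\[(\eta f=\eta g)\;\simeq\;|H(g)|\xrightarrow{\ e_{B_g}\ }\prod_a|B_g(a)|\;\simeq\;\big(e_B(\eta f)=e_B(\eta g)\big).\]
By Lemma~\ref{lem:null}\ref{null:dep}, they extend to a family of maps $(\eta f=v)\to(e_B(\eta f)=e_B(v))$.
By path induction, any such family has the form $p\mapsto\ell\cdot\ap_{e_B}(p)$ for a fixed loop $\ell$.
Concatenation with $\ell$ is an equivalence.
Hence each fiber of $\ap_{e_B}$ on $\eta f=\eta g$ is equivalent to a fiber of $e_{B_g}$, as required.
\end{proof}

\begin{cor}\label{cor:closed}
The universes $\cM_i$ are closed under the ambient basic formers.
\end{cor}
\begin{proof}
Let $X:\cM_i$ and $Y:X\to\cM_j$.
As the claim is a proposition, Lemma~\ref{lem:choice} and the uniqueness of extensions let us assume that $X$ is $|A|$ and $Y$ is $\widehat B$, and that any given elements of $X$ have the form $\eta a$.
Now use the last three propositions.
For unit types, use Lemma~\ref{lem:paths}.
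\end{proof}

\section{Correspondences}\label{sec:corr}

Returning to the empty ambient context, define subobjects
\[\cV_i\equiv\{X:\cU_i\mid\po\to X\in\cM_i\}.\]
Thus $\cV_i$ agrees with $\cM_i$ over $\po$, and places no condition on the value of $X$ at $\star$.
These universes are closed under equivalence, and under the basic formers by Corollary~\ref{cor:closed}.
We are going to build a model $\cV$ whose contexts are the objects of $\sP$, whose types of level $i$ are the maps into $\cV_i$, and whose terms are ambient terms.
Its basic formers are the ambient ones.
To compare it with the syntax, we use relations of the following kind.

Call a relation $R:Y\to X\to\cU_i$ \textbf{functional} if $\sum_xR(y,x)$ is contractible for each $y$, and \textbf{surjective} if $\sum_yR(y,x)$ is merely inhabited for each $x$.
By univalence, passing to graphs identifies functions $Y\to X$ with functional relations.

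\begin{defn}
A \textbf{correspondence} from $A:\Ty_i$ to $X:\cM_i$ is a functional relation $R:\Tm A\to X\to\cU_i$ whose function induces an equivalence $|A|\to X$.
We write $\Corr_i(A,X)$ for the type of these.
\end{defn}

Thus $\Corr_i(A,X)$ is equivalent to $|A|\simeq X$.
The reason for using relations is that they leave room to arrange strict equations in \S\ref{sec:strict}.

Over $\po$, a schema $\Theta$ has an ambient type $\Theta^\syn$ of \emph{syntactic instances}, formed using $\Ty_i$ and $\Tm$.
It also has a type $\Theta^\sem$ of \emph{semantic instances}, formed using $\cV_i$.
We define a relation $\Theta^\bullet$ between them in the usual way for logical relations:
\begin{itemize}
\item Types are related by $\Corr_i$.
\item Terms of related types are related by the given correspondence.
\item Entries $t$ and $t'$ that bind a variable, whose types are related by $R$, are related when $t(a)$ is related to $t'(x)$ for all $a$, $x$ and $r:R(a,x)$.
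\item Lists are related entry by entry.
\end{itemize}
Here ``for all'' means a dependent product, and a list gives a dependent sum; nothing is truncated.
A \textbf{witness} for an operation is an ambient function showing that its syntactic and semantic versions take related arguments to related results.
By composing witnesses, we obtain one for each expression built from operations that have them, and we denote it by a superscript $\bullet$.
In particular, this supplies the correspondences for the types occurring in $\Theta$.
So $\Theta^\bullet$ is defined once the operations occurring in $\Theta$ have been interpreted in $\cV$ and given witnesses.

\begin{lem}[Gluing]\label{lem:glue}
Let $\bS$ be $\bO$ or $\bT$, and suppose that $\cV$ has been made into a model of $\bS$.
Suppose that in the context $\ps$ every operation of $\bS$ has a witness, that the witness for $\Un_i$ is the relation $\Corr_i$, and that the two sides of each equation of $\bS$ receive strictly equal witnesses.
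Then in the context $\ps$, every closed type $A$ of $\bS$ has a correspondence $A^\bullet$ to its interpretation $A^\sem$ in $\cV$, and for every closed term $a:A$ there is an element of $A^\bullet(a,a^\sem)$.
\end{lem}
\begin{proof}
We define a model of $\bS$.
A context consists of a context $\Gamma$ of $\bS$, an object $\Delta$ of $\sP$, and a map $G\to\yo\Gamma\times\Delta$; note that $G$ lies over $\ps$.
Substitutions are compatible triples of morphisms, and the terminal context is $(1,1,\ps)$.
A type consists of $A\in\Ty_i(\Gamma)$, a map $X:\Delta\to\cV_i$, and an element $R:\Corr_i(A,X)$ in the ambient context $G$.
A term consists of terms $a$ of $A$ and $x$ of $X$, and an element of $R(a,x)$ in context $G$.
The extended context is
\[\Big(\Gamma.A,\ \ \Delta.X,\ \ G.\textstyle\sum_{a,x}R(a,x)\Big).\]

An instance of a schema in this model is precisely a syntactic instance over $\Gamma$, a semantic instance over $\Delta$, and an element of $\Theta^\bullet$ over $G$.
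So the witnesses define the operations.
They commute with substitution, which acts by precomposition, and they satisfy the equations by hypothesis.
The terms of $\Un_i$ are the types of level $i$ because of our choice of its witness.
The first two projections are morphisms of models, and the result follows from the initiality of the syntax.
\end{proof}

We will never have to calculate with the eliminators or computation paths of $\bO$ in order to find their witnesses, thanks to the next lemma.

\begin{lem}\label{lem:schema}
The relation $\Theta^\bullet$ is functional and surjective.
The same holds for an extension of a schema, over any related instances of that schema.
In particular, if $\Theta^\sem$ is a proposition, then every syntactic instance is related to every semantic instance.
\end{lem}
\begin{proof}
Both properties are preserved by dependent sums, so it suffices to treat a single entry, by induction on the number of variables that it binds.
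Note that its semantic instances form a null type, by Theorem~\ref{thm:null}.

Suppose that it binds no variables.
The relation $\Corr_i$ is functional by ambient univalence, and surjective by the definition of $\cM_i$.
A correspondence is functional by definition, and surjective by Lemma~\ref{lem:null}\ref{null:dep}.

Otherwise, let the first bound variable have correspondence $R$, with function $e:\Tm A\to X$.
For $r:R(a,x)$, the inductive hypothesis gives a functional and surjective relation from some type $V(a)$ to a null type $Z(x)$.
Let $e_a:V(a)\to Z(ea)$ be its function when $x$ is $ea$.
Since $\sum_xR(a,x)$ is contractible, the relation between $t:\prod_aV(a)$ and $t':\prod_xZ(x)$ is equivalent to
\[\prod_{a:\Tm A}e_a(t(a))=t'(ea).\]
This is functional by Lemma~\ref{lem:null}\ref{null:dep}, and surjective by Lemma~\ref{lem:choice}.
\end{proof}

\begin{prop}\label{prop:basic}
The formation operations of the basic formers have witnesses.
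However these are chosen, their elimination operations have witnesses as well.
\end{prop}
\begin{proof}
Fix related instances of $\Theta_0$.
By functionality, we may assume that the semantic one consists of $|A|$ and $\widehat B$ or $\eta a$, related to the syntactic one by the graphs of $\eta$.
The syntactic instance of $\Theta_1$ is related to a unique semantic instance, and we must show that this is equal to the ambient one.

For identity types, it is a family over $|A|$ with a point over $\eta a$, and its total space is contractible by Proposition~\ref{prop:id}.
For dependent sums, it is a type with a map from $\sum_x\widehat B(x)$, which is an equivalence by Proposition~\ref{prop:sigma}.
For dependent products, it is a type with a map to $\prod_x\widehat B(x)$, which is an equivalence by Proposition~\ref{prop:pi}.
For unit types, it is a pointed contractible type.
In each case ambient univalence gives the desired equality.

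For the ambient basic formers, the type $\Theta_3^\sem$ is contractible over any instance of $\Theta_2$.
So the second statement follows from Lemma~\ref{lem:schema}.
\end{proof}

\section{Universes and inductive types}\label{sec:inductive}

So far we have not used the univalence axiom of $\bO$.
It enters through the following result.

\begin{prop}\label{prop:univ}
Over $\po$, the function $A\mapsto|A|$ induces an equivalence $E:|\Un_i|\to\cM_i$.
\end{prop}
\begin{proof}
The map $E$ exists by Theorem~\ref{thm:null}, and is surjective by definition.
Since $\eta$ is surjective, it remains to show that $\sum_{v:|\Un_i|}(|A|\simeq E(v))$ is contractible for each $A:\Ty_i$.

Let $Q(B)\equiv\Equiv(A,B)$.
This expression is built from the basic formers, so Proposition~\ref{prop:basic} gives $|Q(B)|\simeq(|A|\simeq|B|)$ for all $B$.
Thus $v\mapsto(|A|\simeq E(v))$, which takes values in $\cM_i$, is the extension $\widehat Q$.
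By Proposition~\ref{prop:sigma}, its total space is $|\Sigma_{\Un_i}Q|$.
This is contractible by univalence in $\bO$ and Lemma~\ref{lem:paths}.
\end{proof}

It follows that $\cV_i$ belongs to $\cV_{i+1}$, and we take it as the interpretation of $\Un_i$.
It also follows that $\Corr_i$ is a correspondence from $\Un_i$ to $\cV_i$, as Lemma~\ref{lem:glue} requires.
Function extensionality and univalence hold in $\cV$ because they hold in the ambient theory.
They are propositions there, so Lemma~\ref{lem:schema} provides their witnesses.

We cannot use ambient inductive types in the same way, since the Yoneda embedding does not preserve them.
For instance, $|\Nat|$ contains variables as well as numerals.
Instead we look for types whose universal property holds with respect to $\cV$.

Fix an inductive former and a semantic instance of $\Theta_0$.
We refer to the semantic instances of $\Theta_1$, $\Theta_2$ and $\Theta_3$ as \emph{algebras}, \emph{displayed algebras} and \emph{sections}.
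An algebra is \textbf{inductive} if every displayed algebra over it, with motive in any $\cV_j$, has a contractible type of sections.
We need two standard facts \citep{ags,sojakova}.
\begin{enumerate}[label=(I\arabic*)]
\item The type of paths between two sections $(s,h)$ and $(s',h')$ is equivalent to the type of sections of a displayed algebra with motive $s(z)=s'(z)$.\label{I1}
\item An inductive algebra has a contractible type of homomorphisms to any algebra whose carrier is in some $\cV_j$.
Hence inductive algebras of a given level are unique: even if we require inductivity only for motives of that level, they form a proposition.\label{I2}
\end{enumerate}
In~\ref{I1}, the method for a point constructor sends the inductive hypotheses $p$ to $h\cdot\ap_d(p)\cdot h'^{-1}$.
For pushouts, one can view a section as a point in a fiber of the restriction map from $\prod_zC(z)$ to the type of methods.
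By function extensionality, the action of this map on paths is the restriction map for the motive $s(z)=s'(z)$.
For~\ref{I2}, consider constant motives and apply univalence.

\begin{lem}\label{lem:inductive}
Work over $\po$, with any choice of witnesses for the basic formers, and fix related instances of $\Theta_0$.
Then the algebra related to the syntactic instance of $\Theta_1$ is inductive.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:schema}, any displayed algebra is merely related to a syntactic instance of $\Theta_2$.
The elimination operations of $\bO$ then give a syntactic instance of $\Theta_3$, which is related to some section.
So all the types of sections are merely inhabited.
By~\ref{I1} and Lemma~\ref{lem:whitehead}, they are contractible.
\end{proof}

\begin{prop}\label{prop:inductive}
In the empty ambient context, every semantic instance of $\Theta_0$ has an inductive algebra.
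For the natural numbers, the value of this algebra at $\star$ is equivalent to the discrete space $\mathbb{N}$, with its usual zero and successor.
\end{prop}
\begin{proof}
By~\ref{I2}, the existence of an algebra that is inductive for all motives up to a given sufficiently large level is a proposition, and the algebra does not depend on that level.
So we may check existence on stalks over $\Theta_0^\sem$.
At any object of $\sG$ other than $\star$, the proposition $\po$ holds, and we use Lemma~\ref{lem:inductive} and the surjectivity of $\Theta_0^\bullet$.

At $\star$ we are given global parameters, of level $i$ say, and we have just seen that there is an inductive algebra $Z_0$ over $\po$.
Let $G$ be its value at the empty context of $\bO$.
As that context is terminal in $\sG\setminus\{\star\}$, an extension of the presheaf $Z_0$ to $\sG$ amounts to a space $Y$ over $G$; we denote it by $(Z_0,Y)$.
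For a pushout, let $Y$ be the homotopy pushout of the values of the parameters at $\star$, mapping to $G$ by the constructors of $Z_0$.
In the other cases, an algebra is an algebra for a polynomial functor $P$.
The structure map of $Z_0$ makes $Y\mapsto P(Z_0,Y)(\star)$ into a polynomial endofunctor of spaces over $G$, with data of size less than $\kappa_i$, and we let $Y$ be its initial algebra.
For the natural numbers this functor is $Y\mapsto1+Y$, so that $Y\simeq\mathbb{N}$.

In each case $Z\equiv(Z_0,Y)$ is represented by an algebra in $\cV_i$, and it is initial among the algebras extending $Z_0$.
Let $Z'$ be any global algebra and $g$ a homomorphism from $Z_0$ to its restriction over $\po$.
Pulling $Z'(\star)$ back to $G$ along $g$ gives another algebra extending $Z_0$.
Hence $g$ has a contractible space of extensions to a homomorphism $Z\to Z'$.
By~\ref{I2} for $Z_0$, the space of global homomorphisms $Z\to Z'$ is therefore contractible whenever $Z'$ lies in some $\cV_j$.

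Finally, consider the family of types of sections, indexed by the displayed algebras over $Z$.
Its stalks away from $\star$ are contractible because $Z_0$ is inductive.
A stalk at $\star$ is the space of global sections of a global displayed algebra $C$.
This is a fiber of the map from homomorphisms $Z\to\sum_zC(z)$ to homomorphisms $Z\to Z$, so it too is contractible.
\end{proof}

\section{The strict model}\label{sec:model}

The algebras just constructed satisfy their computation rules only up to homotopy.
We now replace them by equivalent ones for which the rules are strict.
We allow indexed families, so that the result will also apply to correspondences.

Work in an ambient context $\Delta$.
A \emph{signature} of level $k$ consists of a type $I$ and finitely many constructor declarations.
Each declaration consists of a type $J$, a family $Q$ over $J$, and functions $t:J\to I$ and $u:\sum_jQ(j)\to I$, and all these types have level at most $k$.
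A \textbf{point algebra} is a family $Z:I\to\cU_k$ together with, for each declaration, a function
\[c:\prod_{j:J}\Big(\prod_{q:Q(j)}Z(u(j,q))\Big)\to Z(tj).\]
A \emph{displayed} point algebra is a family $C$ over $\sum_IZ$ with methods
\[d:\prod_{j,f}\Big(\prod_qC(fq)\Big)\to C(c(j,f)).\]
A \emph{section} of it is a function $s:\prod_zC(z)$ with paths $h(j,f):s(c(j,f))=d(j,f,s\circ f)$.
The section is \textbf{strict} if the two sides are strictly equal and $h$ is $\refl$.

\begin{lem}[Rectification]\label{lem:rect}
Every point algebra is equal, in the ambient sense, to a point algebra $(Z',c')$ with the following property.
For any ambient type $T$ over $\Delta$, and any displayed point algebra over $(Z',c')$ in context $\Delta.T$, every section is equal to a strict section.
\end{lem}
\begin{proof}
To simplify the notation, suppose that there is one constructor.
Work in the topos $\sP/B$, where $B$ is the total object of the given algebra $Z$.
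For $Y$ over $B$, let $FY$ be the object of pairs $(j,f)$, where $f$ assigns to each $q:Q(j)$ an element of $Y$ with index $u(j,q)$.
We regard $FY$ as lying over $B$ by projecting $f$ to $Z$ and applying $c$.
Let $Y\rightarrowtail Y^+$ be the partial map classifier in $\sP/B$.
Then $Y^+\to B$ has the right lifting property with respect to monomorphisms, so it is an acyclic fibration.

Consider the objects $Y$ equipped with a map $FY\to Y$ and a retraction $Y^+\to Y$.
They are the algebras for the pointed endofunctor $Y\mapsto Y^+\sqcup FY$.
This functor is accessible, so the transfinite construction of \citet{kelly} yields an initial such object $Z'$.
The construction uses only the functor and colimits, and hence commutes with pullback along maps into $\Delta$.
After pullback to a representable object of the presheaf category $\sP$, all the data have cardinality less than $\kappa_k$, and therefore so does the result.
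Thus $Z'$ has fibers of cardinality less than $\kappa_k$.

As a retract of $Z'^+\to B$, the map $Z'\to B$ is an acyclic fibration.
So $Z'$ is a family of types of level $k$ over $I$.
The map $c':FZ'\to Z'$ makes it a point algebra, and $Z'\to B$ is an equivalence that preserves the constructor.
By univalence, $(Z',c')=(Z,c)$.

We claim that any displayed point algebra $E$ over $Z'$ whose types are contractible has a strict section.
Its methods give a map $FE\to E$ over $c'$.
Since $E\to Z'$ is an acyclic fibration and $E\to E^+$ is a monomorphism, the composite $E^+\to Z'^+\to Z'$ lifts to a retraction $E^+\to E$.
Thus $E\to Z'$ is a morphism of algebras for our pointed endofunctor, and the claim follows from initiality.

Now let $(s,h)$ be a section of $(C,d)$ in context $\Delta.T$.
The types $\sum_{y:C(z)}(sz=y)$ are contractible.
They form a displayed point algebra, whose method sends $j$, $f$ and a family of pairs $(gq,pq)$ to
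\[\big(d(j,f,g),\ \ h(j,f)\cdot\ap_{d(j,f,-)}(p)\big),\]
where $p$ is regarded as a path $s\circ f=g$.
Take the product over $T$ and apply the claim.
We obtain a strict section $s'$ of $(C,d)$ and a homotopy $p$ from $s$ to $s'$, such that
\[p(c'(j,f))\equiv h(j,f)\cdot\ap_{d(j,f,-)}(p\circ f).\]
By function extensionality, such a homotopy is a path of sections $(s,h)=(s',\refl)$.
\end{proof}

\begin{thm}\label{thm:model}
The structure $\cV$ extends to a model of $\bE$, in which the inductive formers are interpreted by inductive algebras.
\end{thm}
\begin{proof}
We have already interpreted the basic formers, the universes and the two axioms.
The equations for the basic formers hold because they hold in the ambient theory.

For an inductive former, take the algebra of Proposition~\ref{prop:inductive} in the context $\Theta_0^\sem$.
Its carrier and point constructors form a point algebra, to which we apply Lemma~\ref{lem:rect}.
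Membership in $\cV_i$, the path constructor if there is one, and inductivity can all be transported along the resulting equality.
For each level of motive, choose a section of the generic displayed algebra.
By Lemma~\ref{lem:rect} with $T\equiv\Theta_2^\sem$, its function and its computation paths for point constructors are equal to strict ones.
Transport the computation path for $\glue$ along this equality.
This gives elimination operations satisfying the equations of $\bH$.

Finally, we interpret $\St$ by Lemma~\ref{lem:cover}(iii).
It preserves $\cV_i$, since $\cV_i$ is closed under equivalence, and it satisfies equality reflection by Lemma~\ref{lem:cover}(i).
\end{proof}

In particular, $\cV$ is a model of $\bO$, and the first of our two gluings is now available.

\begin{cor}\label{cor:weak}
The hypotheses of Lemma~\ref{lem:glue} hold for $\bO$.
\end{cor}
\begin{proof}
Only the inductive formers remain.
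By Lemma~\ref{lem:inductive} and~\ref{I2}, the algebra related to the syntactic one is equal to the algebra chosen in Theorem~\ref{thm:model}.
This gives witnesses for the formation operations.
However these are chosen, Lemma~\ref{lem:schema} gives witnesses for the elimination operations, since $\Theta_3^\sem$ is contractible.
\end{proof}

\section{Strict witnesses}\label{sec:strict}

Corollary~\ref{cor:weak} is already enough to show that $\bT$ proves no new statements of $\bO$.
To see that it also defines no new terms, we must glue $\cV$ to the syntax of $\bT$.
In this section we therefore work in the context $\pt$, where both the syntactic and the semantic operations satisfy the equations of $\bT$, and we choose new witnesses that satisfy them too.

First we identify what it means to relate two computation paths that are both reflexivity.
Given witnesses for $\Id$ and $\refl$, a correspondence $R$, and elements $r:R(a,x)$ and $r':R(a',x')$, we write $\Id^\bullet_{r,r'}$ for the resulting correspondence from $\Id(a,a')$ to $x=x'$.

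\begin{lem}\label{lem:refl}
For $r,r':R(a,x)$, the map $(r=r')\to\Id^\bullet_{r,r'}(\refl,\refl)$ that sends $\refl$ to $\refl^\bullet$ is an equivalence.
\end{lem}
\begin{proof}
Since both relations are functional, the type
\[\sum_{x'}\ \sum_{r':R(a,x')}\ \sum_{q:x=x'}\Id^\bullet_{r,r'}(\refl,q)\]
is contractible.
Contracting the pair $(x',q)$ instead, we see that $\sum_{r'}\Id^\bullet_{r,r'}(\refl,\refl)$ is contractible.
\end{proof}

\begin{thm}\label{thm:strict}
The hypotheses of Lemma~\ref{lem:glue} hold for $\bT$.
\end{thm}
\begin{proof}
For dependent products, dependent sums and unit types, we use the usual logical relations:
\begin{align*}
(\Pi_AB)^\bullet(f,f')&\equiv\prod_{a,x}\ \prod_{r:A^\bullet(a,x)}B^\bullet(r)(\app(f,a),f'(x)),\\
(\Sigma_AB)^\bullet(z,(x,y))&\equiv\sum_{r:A^\bullet(\fst z,x)}B^\bullet(r)(\snd z,y),
\end{align*}
and the relation that is constantly the unit type.
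They are functional by Lemma~\ref{lem:schema}.
Their functions are nullifications by Propositions~\ref{prop:pi} and~\ref{prop:sigma} and Lemma~\ref{lem:paths}, so they are correspondences.
The witnesses for the term formers are ambient application, abstraction, pairing and projection.
The $\beta$- and $\eta$-rules for these witnesses are the ambient ones.

Next consider identity types and the inductive formers, in the context $\Delta$ of related instances of $\Theta_0$.
Proposition~\ref{prop:basic} and the proof of Corollary~\ref{cor:weak} provide witnesses for the formation operations.
The correspondence $Z^\bullet$ and the witnesses $c^\bullet$ for the point constructors form a point algebra, as follows.
\begin{itemize}
\item For an inductive former, $I$ is the type of pairs consisting of a syntactic and a semantic element.
For each point constructor, $J$ consists of its syntactic and semantic arguments, together with elements relating the nonrecursive ones, and $t$ applies the constructor on both sides.
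The type $Q(j)$ indexes the recursive arguments.
It is empty for zero, $\mathsf{inl}$ and $\mathsf{inr}$, and it is the unit type for the successor.
For $\mathsf{sup}$, with recursive arguments $f$ and $f'$, it is the type of related pairs $(y,y')$ in their domains, and $u$ sends such a pair to $(\app(f,y),f'(y'))$.
\item For identity types, $I$ consists of related endpoints together with a syntactic and a semantic path to them.
There is one constructor, with no arguments.
\end{itemize}
Replace this point algebra by the one given by Lemma~\ref{lem:rect}.
The property of being a correspondence, and the witness for $\glue$, are carried along by transport.
We do this first for the identity types of all levels, then treat their elimination operations as below, and then repeat both steps for each inductive former.

For the elimination operations, let $T$ be the type of related instances of $\Theta_2$, and let $s^\syn$ and $s^\sem$ be the two eliminators.
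Both satisfy their computation rules strictly.
Hence the family
\[\big(z,\ z',\ r:Z^\bullet(z,z')\big)\longmapsto C^\bullet(r)\big(s^\syn(z),s^\sem(z')\big)\]
is a displayed point algebra over $(Z^\bullet,c^\bullet)$, with methods $d^\bullet$.
Since $\Theta_3^\sem$ is contractible, Lemma~\ref{lem:schema} provides witnesses $s^\bullet$ and $h^\bullet$.
For a point constructor, $h^\bullet$ relates $\refl$ to $\refl$, so by Lemma~\ref{lem:refl} it amounts to a path
\[s^\bullet(c^\bullet(j,f))=d^\bullet(j,f,s^\bullet\circ f).\]
In other words, we have a section of this displayed point algebra.
By Lemma~\ref{lem:rect} it is equal to a strict section.
We use that one instead, and transport the witness for the computation path of $\glue$.
The computation rules for point constructors now hold strictly for the witnesses, and each of the corresponding $h^\bullet$ is $\refl^\bullet$.
For products, sums and unit types we likewise take $h^\bullet$ to be $\refl^\bullet$.

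Universes and the two axioms are treated as in \S\ref{sec:inductive}.
This completes the proof when $\bT$ is $\bH$.

When $\bT$ is $\bE$, the three additional operations form an instance of a schema.
Its semantic instances, over a set $X$, are the types equipped with an equivalence from $X$.
These form a contractible type, so Lemma~\ref{lem:schema} gives witnesses.
The correspondence for $\St A$ is a functional relation into a set, and hence takes values in propositions.
We may therefore replace it by its truncation, transporting the other two witnesses.
By Lemma~\ref{lem:cover}(ii), it is then a subobject.
Now if two related pairs $(a,x,r)$ and $(a',x',r')$ are joined by related paths, equality reflection gives $a\equiv a'$ in the syntax and $x\equiv x'$ in $\cV$, whence also $r\equiv r'$.
So the witnesses satisfy equality reflection.
\end{proof}

\section{Conservativity and canonicity}\label{sec:main}

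We can now extract syntax from semantics.
Let $\bS$ be $\bO$ or $\bT$.

\begin{lem}\label{lem:extract}
Let $A$ be a closed type of $\bS$, and $x$ an element of $A^\sem$ in the ambient context $\ps$.
Then there is a closed term $a:A$ of $\bS$ such that $a^\sem=x$ in that context.
\end{lem}
\begin{proof}
Lemma~\ref{lem:glue} applies, by Corollary~\ref{cor:weak} or Theorem~\ref{thm:strict}.
The correspondence $A^\bullet$ is surjective, so all the stalks of $\sum_{a:\Tm A}A^\bullet(a,x)$ are nonempty.
But $\ps$ is represented by the empty context of $\bS$.
A vertex of the stalk there is therefore a closed term $a$, together with an element of $A^\bullet(a,x)$ in the context $\ps$.
We also have an element of $A^\bullet(a,a^\sem)$, and $A^\bullet$ is functional.
\end{proof}

\begin{thm}\label{thm:main}
Let $\bT$ be $\bH$ or $\bE$, and let $\Gamma\vdash A$ be a type of $\bO$.
For every term $\iota\Gamma\vdash t:\iota A$ of $\bT$, there are a term $\Gamma\vdash a:A$ of $\bO$ and a term of $\Id(\iota a,t)$ in $\bT$.
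Moreover, every type of $\bT$ in context $\iota\Gamma$ is equivalent to the image of a type of $\bO$ in context $\Gamma$.
\end{thm}
\begin{proof}
Suppose first that $\Gamma$ is empty.
By initiality, the interpretation of $\bO$ in $\cV$ factors through $\iota$, so $t^\sem$ is an element of $A^\sem$.
Lemma~\ref{lem:extract} for $\bO$ gives a closed term $a:A$ with $a^\sem=t^\sem$ over $\po$.
Restricting to $\pt$, we have an element of $\Id(\iota a,t)^\sem$ there.
Lemma~\ref{lem:extract} for $\bT$ then gives a closed term of $\Id(\iota a,t)$.

For general $\Gamma$, with variables $\vec x$, apply this to the closed term $\lambda\vec x.t$ of the iterated product $\Pi_\Gamma A$.
If $f$ is the resulting term of $\bO$, then $a\equiv f\vec x$ has the required property.
The last statement is the case $A\equiv\Un_i$.
\end{proof}

In the terminology of \citet{kl-htt}, this says that $\iota$ is a weak equivalence.
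Applying it to identity types, we see that $\iota$ is bijective on homotopy classes of terms, of paths, of paths between paths, and so on.

\begin{cor}\label{cor:HE}
The conclusions of Theorem~\ref{thm:main} also hold for the morphism from $\bH$ to $\bE$.
In particular, equality reflection for copies of all sets is conservative over homotopy type theory.
\end{cor}
\begin{proof}
As before, it suffices to consider a closed type $A$ of $\bH$ and a term $t:A$ of $\bE$.
By Theorem~\ref{thm:main} for $\bH$, there is an equivalence $e:\iota A_0\to A$ in $\bH$, with $A_0$ a type of $\bO$.
By Theorem~\ref{thm:main} for $\bE$, the term $e^{-1}(t)$ is homotopic to the image of some $a:A_0$.
Then $e(\iota a)$ is a term of $\bH$ homotopic to $t$.
\end{proof}

\begin{cor}\label{cor:axioms}
Theorem~\ref{thm:main} remains true if we add to both theories any well-ordered list of constants, each of whose types is a closed type of $\bO$ extended by the earlier constants.
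Likewise, Corollary~\ref{cor:HE} remains true after adding such constants to $\bH$ and $\bE$.
\end{cor}
\begin{proof}
A derivation involves only finitely many constants, and we can treat these as variables of the context.
\end{proof}

This covers excluded middle, the axioms of choice, propositional resizing and Whitehead's principle.
It also covers further higher inductive types, postulated with propositional computation rules.

So far we have made no use of the object $\star$.
Evaluation at the empty context of $\bO$ is a strictly functorial global sections functor with values in simplicial sets, and adjoining $\star$ amounts to gluing along it.
So $\cV$ is an untruncated analogue of the scones of \citet{shulman-inv}, and canonicity follows at once.

\begin{thm}\label{thm:canon}
In each of $\bO$, $\bH$ and $\bE$, every closed term $t:\Nat$ admits a closed term of $\Id(t,\underline n)$ for exactly one numeral $\underline n$.
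In $\bE$, every closed term of $\St\Nat$ is judgmentally equal to some $\inn(\underline n)$.
\end{thm}
\begin{proof}
The terminal object of $\sP$ is represented by $\star$.
By Proposition~\ref{prop:inductive}, the global element $t^\sem$ of $\Nat^\sem$ is therefore homotopic to $\underline n^\sem$ for exactly one $n$.
For that $n$, apply Lemma~\ref{lem:extract} to $\Id(t,\underline n)$.
The second statement follows from the first, since $\inn$ is an equivalence and $\St\Nat$ satisfies equality reflection.
\end{proof}

For $\bH$, this is a version of the theorem of \citet{ks} and \citet{bocquet-rezk}.
For $\bO$, it says that a theory in which nothing reduces nevertheless proves the correct value of each of its programs.

\begin{rmk}
We have not imposed equality reflection on $\Nat$ itself.
The copy $\St\Nat$ has an eliminator that computes judgmentally into types with equality reflection, but only propositionally into general types.
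Our model does not justify more than this: in an inconsistent context, reflection for $\Nat$ and its strict computation rules would together make any two terms of the same type judgmentally equal.
I do not know whether that stronger rule is conservative.

Theorem~\ref{thm:main} also implies that there is an algorithm for removing judgmental equality from a proof, since one can search for the term $a$ and the path.
Our argument gives no bound on the size of the result, and it would be useful to know how large it must be.
\end{rmk}

\end{document}
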